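\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\newcommand{\GG}{\mathcal G}\newcommand{\WW}{\mathcal W}\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}\newcommand{\NN}{\mathcal N}\newcommand{\mm}{\mathfrak m}
\newcommand{\Id}{\mathrm{Id}}\newcommand{\HS}{\mathrm{HS}}\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}\newcommand{\ft}{\widehat}\newcommand{\wt}{\widetilde}
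\newcommand{\s}{\sigma}\newcommand{\ld}{\lambda}\newcommand{\dt}{\partial_t}

\begin{document}

\title[A nonlinear Feldman--H\'ajek theorem]
{A nonlinear Feldman--H\'ajek theorem and the dispersion needed for quasi-invariance of Gaussian measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Lebesgue decomposition of the image of a sufficiently regular Gaussian measure under an arbitrary tame diffeomorphism of a Sobolev scale. The absolutely continuous part comes exactly from the set on which a paradifferential linearization is orthogonal up to a Hilbert--Schmidt operator. As the main application, we classify the dispersion relations of polynomial growth on $\T^d$ for which regular Gaussian measures are quasi-invariant under the nonlinear Schr\"odinger flow. For all the other ones, the transported measure is singular at almost every time. We also prove quasi-invariance for the KP-II equation.
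\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we find a necessary and sufficient condition for a nonlinear flow to preserve the null sets of a regular Gaussian measure. We then use it to decide which dispersion relations make such measures quasi-invariant under the nonlinear Schr\"odinger equation (NLS).

In probability theory, the linear problem was settled by Feldman and H\'ajek \cite{Fel,Haj}. An isomorphism $T$ of the Cameron--Martin space sends a Gaussian measure to an equivalent measure if $T^*T-\Id$ is Hilbert--Schmidt, and to a singular one otherwise. For nonlinear maps, the classical theory provides sufficient conditions. It covers perturbations of the identity with values in the Cameron--Martin space \cite{Kuo,Ra,Kus}, flows of vector fields with values in that space \cite{Cru,AF}, and certain random rotations \cite{UZ}. The flow of a partial differential equation (PDE) is rarely of one of these types.

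On the PDE side, the subject was opened by Tzvetkov \cite{Tz}. Building on \cite{OTz}, Oh, Sosoe, and Tzvetkov \cite{OST} proved that the Gaussian measure $\mu_s$ with Cameron--Martin space $H^s(\T)$ is quasi-invariant under the cubic fourth order NLS for all $s>\frac12$, and that this fails once the dispersion is removed. Quasi-invariance is now known for many other models; see \cite{OTT,PTV,FS,FT,PTV2,ST,TV}. Singularity has been proved for the Szeg\H{o} equation at low regularity \cite{CT}, for fractional NLS in high dimension \cite{Coe}, and for linear transport \cite{dSL}. See also \cite{NT} for the Navier--Stokes equations. For the nonlinear equations, the positive results rest on modified energies or density formulas, and the negative ones on a statistic designed for the equation at hand.

These works raise two questions. Is there one criterion behind both kinds of results? Which property of the dispersion decides between them? We answer both for large $s$.

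\subsection{Gaussian measures and tame maps}

Let $H^0$ be a real Hilbert space with an orthonormal basis $(\varphi_j)_{j\ge1}$, and let $\Lambda\varphi_j=\ld_j\varphi_j$, where $1\le\ld_1\le\ld_2\le\cdots$ and
\[
\#\{j:\ld_j\le N\}\le CN^d
\]
for some $d\ge1$. Let $H^r$ be the space with norm $\|u\|_r=\|\Lambda^ru\|_0$, and set $H^\infty=\bigcap_rH^r$. The model case is $\Lambda=(1-\Delta)^{1/2}$ on $\T^d$. We denote by $\mu_s$ the law of
\[
\sum_{j\geq 1}g_j\ld_j^{-s}\varphi_j,
\]
where the $g_j$ are independent standard real Gaussian variables. It is carried by $H^r$ for $r<s-\frac d2$. We write $P_N$ for the projection onto the modes $\ld_j\le N$, and $\Delta_N=P_N-P_{N/2}$ for $N=1,2,4,\dots$.

The following class of maps is a version of the one in the Nash--Moser theory \cite{Ham}.

\begin{definition}\label{DEF:tame}
Let $a\ge d$. A homeomorphism $\Phi:U\to U'$ between open subsets of $H^a$ is \emph{tame of order $a$} if both $\Phi$ and $\Phi^{-1}$ have the following property, stated for $\Phi$. Each point of $U$ is the center of an open ball $B\subset U$ of $H^a$ such that $\Phi:B\cap H^\infty\to H^\infty$ is $C^2$, and
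\begin{align}
\|\Phi(w)\|_r&\le C_r(1+\|w\|_r),\label{T0}\\
\|D\Phi(w)h\|_r&\le C_r\big(\|h\|_r+\|w\|_{r+a}\|h\|_a\big),\label{T1}\\
\|D^2\Phi(w)[h,h']\|_r&\le C_r\big(\|h\|_{r+a}\|h'\|_a+\|h\|_a\|h'\|_{r+a}
+\|w\|_{r+a}\|h\|_a\|h'\|_a\big)\label{T2}
\end{align}
for all $r\ge a$, $w\in B\cap H^\infty$, and $h,h'\in H^\infty$.
\end{definition}

Here, $C^2$ means that the first two directional derivatives exist and are jointly continuous. For the time-$t$ map of an evolution equation, \eqref{T0}--\eqref{T2} are the usual energy estimates for the equation and for its first two variations. The loss of derivatives in \eqref{T1} and \eqref{T2} leaves room for quasilinear equations.

\subsection{A nonlinear Feldman--H\'ajek theorem}

At a $\mu_s$-typical point, the derivative $D\Phi(u)$ need not act on $H^s$. We replace it by
\begin{equation}\label{para}
T_\Phi(u)=\sum_{N}D\Phi(P_{\sqrt N}\,u)\,\Delta_N ,
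\end{equation}
omitting the finitely many $N$ for which $P_{\sqrt N}\,u\notin U$. Only linearizations at smooth points appear in this formula. It is modeled on the paradifferential telescoping of Meyer \cite{Mey} and H\"ormander \cite{Hor}.

\begin{theorem}\label{THM:1}
Let $\Phi:U\to U'$ be tame of order $a$, and let $s\ge20a$. Then $T_\Phi(u)$ is bounded on $H^s$ for each $u\in U\cap H^{s-a}$, and the set
\[
\GG_\Phi=\big\{u\in U\cap H^{s-a}:\ T_\Phi(u)^*T_\Phi(u)-\Id\ \text{is Hilbert--Schmidt on }H^s\big\}
\]
satisfies
\[
\Phi_*(\ind_{\GG_\Phi}\mu_s)\sim\ind_{\Phi(\GG_\Phi)}\mu_s
\qquad\text{and}\qquad
\Phi_*(\ind_{U\setminus\GG_\Phi}\mu_s)\perp\mu_s .
\]
In particular, $\Phi_*(\ind_U\mu_s)$ is absolutely continuous with respect to $\mu_s$ if and only if $\mu_s(U\setminus\GG_\Phi)=0$, and it is singular if and only if $\mu_s(\GG_\Phi)=0$.
\end{theorem}

Here, $\sim$ denotes mutual absolute continuity, and the adjoint is taken in $H^s$. For linear $\Phi$, this is the Feldman--H\'ajek criterion. The theorem assumes no smoothing, Hamiltonian structure, or conservation law, and the condition to be checked is linear and deterministic.

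Let us describe the proof. Locally, we establish an exact factorization
\[
\Phi=A\circ(\Id+K),
\]
with the following properties.
\begin{itemize}
\item[(i)] The map $K$ is a smoothing contraction, so that $\Id+K$ preserves absolute continuity.
\item[(ii)] Each Fourier coefficient of $A(\xi)$ is an affine function of $\xi$, whose coefficients depend only on much lower Fourier coefficients of the \emph{output} $A(\xi)$.
\end{itemize}
By (ii), the coordinates of $A(\xi)$ are conditionally Gaussian. We can therefore use the predictable form of Kakutani's criterion due to Kabanov, Liptser, and Shiryaev \cite{KLS}. The frequency gap in (ii) converts that criterion into the Hilbert--Schmidt condition. The use of adaptedness is related to the random rotations of \cite{UZ}.

\begin{remark}
(i) There is no zero-one law in general. If $\Phi$ fixes the first coordinate $u_1$ and multiplies all the others by $e^{f(u_1)}$, then $\GG_\Phi=\{f(u_1)=0\}$.

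(ii) We have not optimized the condition $s\ge20a$. Our results concern high regularity, and they do not recover sharp ranges of $s$ such as the one in \cite{OST}.
\end{remark}

\subsection{Quasi-invariance and singularity for a general dispersion}

Consider
\begin{equation}\label{NLS}
i\dt u=\omega(D)u\pm|u|^{2p}u,\qquad (x,t)\in\T^d\times\R,
\end{equation}
where $p\in\N$ and $\omega:\Z^d\to\R$ is \emph{any} function with $|\omega(n)|\les\jb n^\alpha$ for some $\alpha\ge0$. We view $H^0=L^2(\T^d;\C)$ as a real Hilbert space. Let $U_t$ be the open set of data in $H^{d+1}$ whose solution exists up to time $t$, and let $\Phi_t:U_t\to U_{-t}$ be the solution map. For $k\in\Z^d$, define $\Gamma(k)\in(0,\infty]$ by
\begin{equation}\label{Gamma}
\Gamma(k)=\sum_{n\in\Z^d}\bigg(\frac1{\jb{\omega(n)+\omega(k-n)}^2}
+\frac{(|n|^2-|n-k|^2)^2}{\jb n^4\,\jb{\omega(n)-\omega(n-k)}^2}\bigg).
\end{equation}

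\begin{theorem}\label{THM:2}
Let $s\ge s_*:=20p(d+1)+2\alpha$.
\begin{itemize}
\item[(i)] If $\sup_k\jb k^{-2(s-s_*)}\Gamma(k)<\infty$, then $(\Phi_t)_*(\ind_{U_t}\mu_s)\sim\ind_{U_{-t}}\mu_s$ for every $t\in\R$.
\item[(ii)] If $\sup_k\jb k^{-2(s+s_*)}\Gamma(k)=\infty$, then $(\Phi_t)_*(\ind_{U_t}\mu_s)\perp\mu_s$ for almost every $t\in\R$.
\end{itemize}
Consequently, $\mu_s$ is quasi-invariant in the sense of \textup{(i)} for all large $s$ if and only if
\begin{equation}\label{cond}
\sup_{k\in\Z^d}\jb k^{-m}\Gamma(k)<\infty\quad\text{for some }m\geq 0.
\end{equation}
If \eqref{cond} fails, then the singularity in \textup{(ii)} holds for every $s\ge s_*$.
\end{theorem}

No smoothness, symmetry, or ellipticity of $\omega$ is assumed, and the data need not be small. The first term in \eqref{Gamma} measures the creation of pairs of high frequencies $n$ and $k-n$. The second measures the scattering of a high frequency from $n-k$ to $n$. The next result shows that the order of the dispersion does not decide the matter.

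\begin{corollary}\label{COR}
\textup{(i)} Let $d=1$ and let $\omega$ be a polynomial. Then \eqref{cond} holds if and only if there is no $k\in\Z$ for which $\omega(n)+\omega(k-n)$ is independent of $n$.

\textup{(ii)} Let $\omega(n)=n\cdot Qn$, where $Q$ is a real symmetric matrix. Then \eqref{cond} holds if and only if $Q$ is definite and either $d\le2$, or $d=3$ and $Q$ is a multiple of the identity.

\textup{(iii)} Let $\omega(n)=|n|^\alpha$ with $\alpha>0$. Then \eqref{cond} holds if and only if $\alpha>\frac d2$.
\end{corollary}

Thus every hyperbolic NLS makes regular Gaussian measures singular, whatever the arithmetic nature of its coefficients. On $\T^3$, so does every anisotropic perturbation of the Laplacian of the form $n\cdot Qn$. For large $s$, part (i) covers the mixed fourth order equation with resonant coefficients, which was left open in \cite{OST}. The threshold in (iii) is the one identified, and conjectured to be sharp, by Coe \cite{Coe}.

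\begin{remark}
Coe and Tolomeo \cite{CT} proposed a heuristic test for quasi-invariance: the logarithm of the formal density, computed along the linear flow, should have finite variance. The sums in \eqref{Gamma} correspond to the terms of this variance with two high frequencies. Theorem \ref{THM:2} shows that these terms decide the problem for large $s$. We do not know whether exceptional non-zero times can occur in (ii).
\end{remark}

\subsection{Quasi-invariance under the KP-II equation}

Theorem \ref{THM:1} applies equally well when the nonlinearity contains derivatives. As an example, consider
\begin{equation}\label{KP}
\dt u+\partial_x^3u+\partial_x^{-1}\partial_y^2u+u\partial_xu=0,\qquad(x,y)\in\T^2,
\end{equation}
on the space $H^0$ of real $L^2$-functions with zero mean in $x$. Bourgain \cite{Bo} proved that \eqref{KP} is globally well-posed in $H^r$ for $r\ge0$. To our knowledge, the following is the first quasi-invariance result for this equation.

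\begin{theorem}\label{THM:3}
Let $s\ge100$. Then $\mu_s$ is quasi-invariant under the flow of \eqref{KP}.
\end{theorem}

\subsection{Organization of the paper}

Section \ref{SEC:2} fixes the notation. In Section \ref{SEC:3}, we deduce Theorem \ref{THM:1} from the factorization (Proposition \ref{PROP:fac}), which is proved in Section \ref{SEC:4}. Section \ref{SEC:5} contains the proofs of Theorem \ref{THM:2} and Corollary \ref{COR}, and Section \ref{SEC:6} that of Theorem \ref{THM:3}.

\section{Notations}\label{SEC:2}

We write $A\asymp B$ for $A\les B\les A$, and $\jb x=(1+|x|^2)^{1/2}$. Throughout,
\[
\s=s-a\ge19a,\qquad \mu=\mu_s,\qquad\Psi=\Phi^{-1},\qquad e_j=\ld_j^{-s}\varphi_j .
\]
Since $\sum_j\ld_j^{-2a}<\infty$, we have $\mu(H^\s)=1$, and the inclusion $H^{s+a}\subset H^s$ is Hilbert--Schmidt. The inner product $\jb{\cdot,\cdot}_s$ of $H^s$ extends to a pairing of $H^{s+a}$ with $H^\s$. We identify $v\in H^\s$ with the sequence $(\jb{v,e_j}_s)_j$, so that $\mu$ is the standard Gaussian measure on $\R^\N$.

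We record some consequences of Definition \ref{DEF:tame}. For $w\in U\cap H^\infty$, the operator $D\Phi(w)$ extends to an isomorphism of each $H^r$, $r\ge a$, with inverse $D\Psi(\Phi(w))$. Integrating \eqref{T2} along a segment gives
\begin{equation}\label{D1}
\|(D\Phi(w)-D\Phi(w'))h\|_r\les(\|w\|_{r+a}+\|w'\|_{r+a})\|h\|_a+\|w-w'\|_a\|h\|_{r+a}
\end{equation}
for $w,w'\in B\cap H^\infty$. On a subset of $B$ which is bounded in $H^\s$, and for $a\le r\le\s-a$, we have
\begin{equation}\label{D2}
\begin{aligned}
&\|\Phi(w)\|_\s\les1,\qquad\|\Phi(w)-\Phi(w')\|_r\les\|w-w'\|_r,\qquad\|D\Phi(w)h\|_r\les\|h\|_r,\\
&\|(D\Phi(w)-D\Phi(w'))h\|_a\les\|w-w'\|_{2a}\|h\|_{2a}.
\end{aligned}
\end{equation}
By density, $D\Phi(u)$ is defined for $u\in B\cap H^\s$, and \eqref{D2} holds at such points. For $2a\le r\le\s-a$, the operator $D\Phi(u)$ is an isomorphism of $H^r$ with inverse $D\Psi(\Phi(u))$. The same statements hold for $\Psi$. In particular, $\Phi(U\cap H^\s)=U'\cap H^\s$.

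\section{Proof of Theorem \ref{THM:1}: Lebesgue decomposition of the transported measure}\label{SEC:3}

\subsection{Basic reduction of the problem}

\begin{definition}\label{DEF:adapted}
An \emph{adapted affine map} $A:H^\s\to\R^\N$, $\xi\mapsto y$, is a map defined by a recursion
\begin{equation}\label{rec}
y_j=b_j(y)+\jb{\ell_j(y),\xi}_s,\qquad j\geq1,
\end{equation}
where $b_j\in\R$ and $\ell_j\in H^{s+a}$ are Borel functions of $y_1,\dots,y_{j-1}$. We also require a non-decreasing unbounded sequence $(n_m)_{m\ge1}$ of positive integers such that $\ell_j$ depends only on $y_1,\dots,y_{n_m}$ whenever $j\le n_{m+2}$.

Set $I_m=\{j:n_{m+1}<j\le n_{m+2}\}$ and $G_{ij}(y)=\jb{\ell_i(y),\ell_j(y)}_s$. We call $y$ \emph{regular} if $G(y)$ is an isomorphism of $\ell^2(\N)$ and
\begin{equation}\label{reg}
\sum_jb_j(y)^2+\sum_mn_m\sum_{j\in I_m}\sum_{i\le n_m}G_{ij}(y)^2<\infty .
\end{equation}
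\end{definition}

The key step is the following proposition, whose proof is given in Section \ref{SEC:4}.

\begin{proposition}\label{PROP:fac}
Let $\Phi$ and $s$ be as in Theorem \ref{THM:1}.

\textup{(i)} Let $u\in U\cap H^\s$ and $v=\Phi(u)$. Then $T_\Phi(u)$ and $T_\Psi(v)$ are bounded on $H^s$, and they are inverse to each other modulo Hilbert--Schmidt operators.

\textup{(ii)} Each point of $U'\cap H^\s$ has an open neighborhood $\WW\subset U'$ in $H^\s$, an adapted affine map $A$, and a map $K:\Psi(\WW)\to H^{s+a}$ such that, for $u,u'\in\Psi(\WW)$,
\begin{gather}
\|K(u)-K(u')\|_{4a}\le\tfrac12\|u-u'\|_{2a},\label{lip}\\
\Phi(u)=A(u+K(u)).\label{fac}
\end{gather}
Moreover, every $v\in\WW$ is regular, and $G(v)-\Id$ is Hilbert--Schmidt if and only if $\Psi(v)\in\GG_\Phi$.
\end{proposition}

We now study the two factors in \eqref{fac} separately.

\subsection{Smoothing perturbations of the identity}

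The next lemma is a Lipschitz variant of a theorem of Kuo \cite{Kuo}. It is important that the Lipschitz bound is needed only in weak norms.

\begin{lemma}\label{LEM:Kuo}
Let $E\subset H^\s$ be a Borel set, and let $K:E\to H^{s+a}$ satisfy \eqref{lip}. Then $(\Id+K)_*(\ind_E\mu)\ll\mu$.
\end{lemma}

\begin{proof}
After splitting $E$ into countably many Borel sets, we may assume that $\|u\|_\s\le R$ and $\|K(u)\|_{s+a}\le R$ on $E$. Fix $N$ and $z=(\Id-P_N)u$. The map $F(x)=x+P_NK(x+z)$ is injective on the slice $\{x\in P_NH^0:x+z\in E\}$.

By Kirszbraun's theorem, $P_NK(\cdot+z)$ extends to $P_NH^0$ with the bound \eqref{lip}. With respect to $\|\cdot\|_{2a}$, the derivative $J$ of this extension has operator norm at most $\frac12$ and trace norm at most $\frac12\sum_j\ld_j^{-2a}$. Hence
\[
|\det(\Id+J)|\ge\exp\Big(-\sum_j\ld_j^{-2a}\Big)
\]
almost everywhere. On the slice, we also have
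\[
\big|\|F(x)\|_s^2-\|x\|_s^2\big|\le2\|x\|_\s\|K\|_{s+a}+\|K\|_s^2\le3R^2.
\]
The area formula and Fubini's theorem now give $(\Id+P_NK)_*(\ind_E\mu)\le C\mu$, with $C$ independent of $N$. We conclude by testing against non-negative bounded continuous functions on $H^\s$ and letting $N\to\infty$.
\end{proof}

\subsection{Adapted affine maps}

We first recall the Gaussian case of the criterion in \cite{KLS}, with its short proof.

\begin{lemma}\label{LEM:KLS}
Let $\nu$ be a probability measure on $\R^\N$ under which the law of $y_j$, given $y_1,\dots,y_{j-1}$, is Gaussian with mean $\zeta_j$ and standard deviation $c_j>0$. Let
\[
\mathcal C=\Big\{\sum_j\big(\zeta_j^2+(c_j-1)^2\big)<\infty\Big\}.
\]
Then $\ind_{\mathcal C}\nu\ll\mu$ and $\ind_{\mathcal C^c}\nu\perp\mu$.
\end{lemma}

\begin{proof}
The set $\mathcal C$ is the convergence set of $\frac12\sum_j(\zeta_j^2+c_j^2-1-2\log c_j)$. Replace the conditional laws by the standard Gaussian from the first index at which this sum exceeds $R$. The resulting measure has relative entropy at most $R$ with respect to $\mu$, and it agrees with $\nu$ on the set where the sum is at most $R$. This proves the first claim.

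Let $z_n$ be the density of $\nu$ with respect to $\mu$ on the first $n$ coordinates, and let
\[
h_j=\Big(\frac{2c_j}{1+c_j^2}\Big)^{1/2}\exp\Big(-\frac{\zeta_j^2}{4(1+c_j^2)}\Big).
\]
Then $z_n^{-1/2}/\prod_{j\le n}h_j$ is a positive $\nu$-martingale, and $\prod_jh_j=0$ on $\mathcal C^c$. Thus $z_n\to\infty$ $\nu$-almost surely on $\mathcal C^c$, whereas $\sup_nz_n<\infty$ $\mu$-almost surely.
\end{proof}

\begin{lemma}\label{LEM:adapted}
Let $A$ be an adapted affine map and let $\nu=A_*\mu$. The restriction of $\nu$ to the regular points at which $G-\Id$ is Hilbert--Schmidt is absolutely continuous with respect to $\mu$. Its restriction to the other regular points is singular.
\end{lemma}

\begin{proof}
\emph{Step 1: conditional laws.} Whenever $\ell_j(y)$ lies in the span of the preceding vectors, replace it by the first $e_i$ outside that span. This preserves the conditions of Definition \ref{DEF:adapted}, and it does not change \eqref{rec} at the regular points under consideration. So we may assume that the $\ell_j(y)$ are always linearly independent. The Gram--Schmidt process gives
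\[
\ell_j=\sum_{i\le j}c_{ji}f_i,\qquad c_{jj}>0,
\]
with $(f_i)$ orthonormal in $H^s$. Here, $f_j$ and $c_{ji}$ are functions of $\ell_1,\dots,\ell_j$.

Let $\xi$ have law $\mu$, and set $y=A(\xi)$, $\eta_j=\jb{f_j(y),\xi}_s$, and $\FF_n=\sigma(y_1,\dots,y_n)$. Then
\[
y_j=\zeta_j+c_{jj}\eta_j,\qquad\zeta_j=b_j+\sum_{i<j}c_{ji}\eta_i .
\]
By induction, $\FF_n=\sigma(\eta_1,\dots,\eta_n)$ and, given $\FF_n$, the vector $\xi-\sum_{i\le n}\eta_if_i$ is a standard Gaussian on the orthogonal complement of $f_1,\dots,f_n$. Since $f_{n+1}$ is $\FF_n$-measurable, the $\eta_j$ are independent standard Gaussians. Thus Lemma \ref{LEM:KLS} applies with $c_j=c_{jj}$. It remains to show that, almost surely on the event that $y$ is regular, $y\in\mathcal C$ if and only if $G-\Id$ is Hilbert--Schmidt.

\emph{Step 2: the conditional means.} For $j\in I_m$, write $\zeta_j=b_j+\zeta_j'+\zeta_j''$, where $\zeta_j'$ collects the terms with $i\le n_m$. The sum $\sum_{i\le n_m}c_{ji}^2$ is the squared length of the projection of $\ell_j$ onto the span of $\ell_1,\dots,\ell_{n_m}$. At a regular point, it is therefore at most $\|G^{-1}\|\sum_{i\le n_m}G_{ij}^2$. Also, $\sum_{i\le n}\eta_i^2=O(n)$ almost surely. By \eqref{reg} and the Cauchy--Schwarz inequality,
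\begin{equation}\label{far}
\sum_m\sum_{j\in I_m}\Big((\zeta_j')^2+\sum_{i\le n_m}c_{ji}^2\Big)<\infty
\end{equation}
almost surely on the regular event. Next, set
\[
X_m=\sum_{j\in I_m}(\zeta_j'')^2,\qquad x_m=\sum_{j\in I_m}\sum_{n_m<i<j}c_{ji}^2 .
\]
The coefficients $c_{ji}$ here are $\FF_{n_m}$-measurable, while the $\eta_i$ with $i>n_m$ are independent of $\FF_{n_m}$. Hence $\E[X_m|\FF_{n_m}]=x_m$ and $\E[X_m^2|\FF_{n_m}]\le3x_m^2$. The Paley--Zygmund inequality gives
\[
\E[\min(X_m,1)\,|\,\FF_{n_m}]\asymp\min(x_m,1).
\]
Since $X_m$ is $\FF_{n_{m+2}}$-measurable, we can apply L\'evy's conditional Borel--Cantelli lemma to the even and to the odd values of $m$. It shows that, almost surely, $\sum X_m<\infty$ if and only if $\sum x_m<\infty$. In view of \eqref{reg} and \eqref{far}, the condition $y\in\mathcal C$ is thus equivalent, almost surely on the regular event, to
\begin{equation}\label{chol}
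\sum_{i<j}c_{ji}^2+\sum_j(c_{jj}-1)^2<\infty .
\end{equation}

\emph{Step 3: the Gram matrix.} Let $G_n$ be the upper left $n\times n$ block of $G$. Then
\[
\operatorname{tr}(G_n-\Id)-\log\det G_n=\sum_{i<j\le n}c_{ji}^2+\sum_{j\le n}(c_{jj}^2-1-\log c_{jj}^2).
\]
At a regular point, the eigenvalues of $G_n$ and the numbers $c_{jj}^2$ lie in a fixed compact subset of $(0,\infty)$, on which $x-1-\log x\asymp(x-1)^2$. The left-hand side is then comparable to $\|G_n-\Id\|_{\HS}^2$, and the right-hand side to a partial sum of \eqref{chol}. Letting $n\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}

The set $\GG_\Phi$ is Borel, since each $\jb{T_\Phi(u)e_i,T_\Phi(u)e_j}_s$ is a Borel function of $u$. Let $\WW$ be as in Proposition \ref{PROP:fac}. By \eqref{fac} and Lemma \ref{LEM:Kuo},
\[
\Phi_*(\ind_{\Psi(\WW)}\mu)\ll\ind_\WW A_*\mu .
\]
By Lemma \ref{LEM:adapted}, the measure on the right is absolutely continuous on $\Phi(\GG_\Phi)$ and singular on its complement. Countably many sets $\WW$ cover $U'\cap H^\s$. Therefore,
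\[
\Phi_*(\ind_{\GG_\Phi}\mu)\ll\mu,\qquad\Phi_*(\ind_{U\setminus\GG_\Phi}\mu)\perp\mu .
\]
Modulo Hilbert--Schmidt operators, an invertible operator is orthogonal if and only if its inverse is. Proposition \ref{PROP:fac}\,(i) thus gives $\Phi(\GG_\Phi)=\GG_\Psi$. Applying what we have proved to $\Psi$, we obtain $\Psi_*(\ind_{\GG_\Psi}\mu)\ll\ind_{\GG_\Phi}\mu$, that is, $\ind_{\Phi(\GG_\Phi)}\mu\ll\Phi_*(\ind_{\GG_\Phi}\mu)$. This proves Theorem \ref{THM:1}.

\section{Proof of Proposition \ref{PROP:fac}: Factorization of a tame map}\label{SEC:4}

\subsection{Paradifferential calculus at a fixed point}

Fix $u\in U\cap H^\s$ and $v=\Phi(u)$. In this subsection, all constants may depend on $u$. An \emph{approximation} of $u$ is a dyadic sequence $w_N\in U\cap H^\infty$ such that
\begin{equation}\label{app}
\|w_N-u\|_a\les N^{-(\s-a)/2},\qquad\|w_N\|_r\les_rN^{(r-\s)_+/2}\quad(r\ge a).
\end{equation}
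After finitely many terms are changed, $P_{\sqrt N}\,u$ is an approximation. By \eqref{T0} and \eqref{D2}, $\Phi$ and $\Psi$ send approximations to approximations. All but finitely many $w_N$ lie in the ball $B$ around $u$, so \eqref{T1} holds at all the $w_N$ with uniform constants.

We call an operator \emph{negligible} if it is bounded from $H^r$ to $H^{r+a}$ for every $r\ge4a$. Such an operator is Hilbert--Schmidt on $H^s$.

\begin{lemma}\label{LEM:calc}
Let $(w_N)$ be an approximation of $u$, and let $L=\sum_N\Delta_ND\Phi(w_N)$.
\begin{itemize}
\item[(i)] $T_\Phi(u)$ is bounded on $H^r$ for every $r>a$.
\item[(ii)] $L-T_\Phi(u)$, $T_\Phi(u)T_\Psi(v)-\Id$, and $T_\Psi(v)T_\Phi(u)-\Id$ are negligible.
\item[(iii)] If $L$ is an isomorphism of $H^{4a}$, then it is an isomorphism of $H^r$ for every $r\ge4a$.
\end{itemize}
\end{lemma}

\begin{proof}
We say that $h$ is \emph{localized at $N$} if $\|h\|_q\les_qN^q$ for all $q\ge a$. By \eqref{T1} and \eqref{app},
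\begin{equation}\label{loc}
h\text{ localized at }N\text{ and }M\le N^2\quad\Longrightarrow\quad D\Phi(w_M)h\text{ localized at }N.
\end{equation}
This holds for any approximation and any real $N\geq1$. In particular,
\[
\|\Delta_MD\Phi(w_N)\Delta_Nf\|_r\les(M/N)^{r-q}\|\Delta_Nf\|_r\qquad(q\ge a).
\]
Taking $q=a$ and $q=r+1$, we obtain (i) from Schur's test.

Let $(w_N')$ be a second approximation of $u$. We claim that, if $h$ is localized at $N$, then
\begin{equation}\label{claim}
\|Lh-D\Phi(w_N')h\|_r\les N^{r-2a}\qquad(r\ge5a).
\end{equation}
To see this, write the difference as $\sum_M\Delta_Mh_M$, with $h_M=(D\Phi(w_M)-D\Phi(w_N'))h$, and consider three ranges.

\smallskip\noindent
$\bullet$ If $M\le\sqrt N$, then $\|h_M\|_a\les N^a$ by \eqref{loc}. These terms contribute $O(N^{(r-a)/2+a})$, which is $O(N^{r-2a})$.

\smallskip\noindent
$\bullet$ If $\sqrt N<M\le N^2$, we may assume that $N$ is large. Then $\|w_M-w_N'\|_a\les N^{-(\s-a)/4}\le N^{-4a}$, and \eqref{D1} gives
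\[
\|h_M\|_r\les N^{(r+a-\s)_++a}+N^{-4a}N^{r+a}\les N^{r-3a}.
\]
There are $O(\log N)$ such terms.

\smallskip\noindent
$\bullet$ If $M>N^2$, then $h$ is also localized at $\sqrt M$, and so is $h_M$ by \eqref{loc}. Thus $\|\Delta_Mh_M\|_r\les M^{r-q}M^{q/2}$ for every $q\geq a$. With $q=2r+2$, these terms contribute $O(1)$.

\smallskip\noindent
This proves \eqref{claim}.

Let $f=\Delta_Nf$ with $\|f\|_0=1$. First apply \eqref{claim} with $h=f$ and $w_N'=P_{\sqrt N}\,u$, and sum over $N$. This shows that $L-T_\Phi(u)$ is negligible. Next take $h=D\Psi(P_{\sqrt N}\,v)f$ and $w_N'=\Psi(P_{\sqrt N}\,v)$. Then $h$ is localized at $N$ and $D\Phi(w_N')h=f$, so $LT_\Psi(v)-\Id$ is negligible. In both cases, the finitely many exceptional $N$ contribute a negligible operator. Hence $T_\Phi(u)T_\Psi(v)-\Id$ is negligible. Exchanging $\Phi$ and $\Psi$ completes (ii).

By (i) and (ii), $L$ is bounded on $H^r$ for $r\ge4a$, and $T_\Psi(v)L-\Id$ is negligible. If $h\in H^{4a}$ and $Lh\in H^r$, then iterating the identity $h=T_\Psi(v)Lh-(T_\Psi(v)L-\Id)h$ gives $h\in H^r$. This proves (iii).
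\end{proof}

Proposition \ref{PROP:fac}\,(i) follows at once.

\subsection{Construction of the smoothing part}

Fix $v^0\in U'\cap H^\s$. Choose balls $B$ around $\Psi(v^0)$ and $B'$ around $v^0$ as in Definition \ref{DEF:tame}, with $\Psi(B')\subset B$. Given a small $\eps>0$, choose $v_*\in H^\infty$ with $\|v_*-v^0\|_\s<\eps$, and let
\[
\WW=\{v\in H^\s:\|v-v_*\|_\s<\eps\}\subset B'.
\]
For $v\in\WW$, set $u=\Psi(v)$ and
\[
v_1=v_2=v_*,\qquad v_N=v_*+P_{\sqrt N}(v-v_*)\quad(N\ge4),\qquad w_N=\Psi(v_N).
\]
Here, the subscripts are dyadic. Then $v_N\in\WW\cap H^\infty$, and $v_N$ depends only on $P_{N/2}v$. The sequence $(w_N)$ is an approximation of $u$, with constants that depend on $v_*$. Define
\begin{gather*}
L(v)=\sum_N\Delta_ND\Phi(w_N),\qquad\EE(v)=\sum_N\Delta_N\EE_N,\\
\EE_N=\Phi(u)-\Phi(w_N)-D\Phi(w_N)(u-w_N).
\end{gather*}

\begin{lemma}\label{LEM:K}
If $\eps$ is small enough, then $L(v)$ is an isomorphism of $H^r$ for all $r\ge4a$ and all $v\in\WW$. Moreover, $K(u):=L(v)^{-1}\EE(v)$ belongs to $H^{s+a}$ and satisfies \eqref{lip}.
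\end{lemma}

\begin{proof}
All estimates in this proof use only the $H^\s$-bounds on $u$ and $w_N$. Their constants are therefore independent of $\eps$ and $v_*$. By \eqref{D2},
\begin{equation}\label{delta}
\|u-w_N\|_{2a}\les\eps N^{-(\s-2a)/2}\le\eps N^{-17a/2}.
\end{equation}
It follows that
\[
\|(L(v)-D\Phi(u))h\|_{9a}\les\sum_NN^{8a}\|u-w_N\|_{2a}\|h\|_{2a}\les\eps\|h\|_{2a}.
\]
For small $\eps$, the operator $L(v)$ is thus invertible on $H^{4a}$ and on $H^{9a}$, with uniformly bounded inverses. Lemma \ref{LEM:calc}\,(iii) gives the first assertion.

Taylor's formula and \eqref{T2}, extended to non-smooth $u$ by density, give
\[
\|\EE_N\|_a\les\|u-w_N\|_{2a}^2,\qquad\|\EE_N\|_{\s-a}\les\|u-w_N\|_a\les N^{-9a}.
\]
The first bound yields $\|\EE(v)\|_{9a}\les\eps^2$, and hence
\begin{equation}\label{Ksmall}
\|K(u)\|_{9a}\les\eps^2.
\end{equation}
The second yields $\|\Delta_N\EE_N\|_{s+a}\les N^{3a-9a}$. Thus $\EE(v)\in H^{s+a}$, and so $K(u)\in H^{s+a}$.

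Now let $v$ move along a segment in $\WW\cap H^\infty$, and denote derivatives along it by a dot. By \eqref{D2},
\[
\|\dot u\|_{2a}+\|\dot w_N\|_{2a}\les\|\dot v\|_{2a},\qquad\|\dot w_N\|_{9a}\les\|\dot v_N\|_{9a}\les N^{7a/2}\|\dot v\|_{2a}.
\]
We have
\[
\dot\EE_N=(D\Phi(u)-D\Phi(w_N))\dot u-D^2\Phi(w_N)[\dot w_N,u-w_N],
\]
so $\|\dot\EE_N\|_a\les\eps N^{-17a/2}\|\dot v\|_{2a}$ by \eqref{delta}. Using \eqref{T2} with $r=8a$, we also have
\[
\|\Delta_ND^2\Phi(w_N)[\dot w_N,h]\|_{4a}\les N^{-4a}\|\dot w_N\|_{9a}\|h\|_{9a}\les N^{-a/2}\|\dot v\|_{2a}\|h\|_{9a}.
\]
Integrating along the segment and summing over $N$, we obtain
\begin{align*}
\|\EE(v)-\EE(v')\|_{4a}&\les\eps\|v-v'\|_{2a},\\
\|(L(v)-L(v'))h\|_{4a}&\les\|v-v'\|_{2a}\|h\|_{9a}.
\end{align*}
Each term of the two series is continuous in $v\in H^\s$, so these bounds extend to all $v,v'\in\WW$. Finally, with $u'=\Psi(v')$,
\[
L(v)\big(K(u)-K(u')\big)=\EE(v)-\EE(v')-\big(L(v)-L(v')\big)K(u').
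\]
Together with \eqref{Ksmall} and \eqref{D2}, this gives $\|K(u)-K(u')\|_{4a}\les\eps\|u-u'\|_{2a}$. We obtain \eqref{lip} by taking $\eps$ small.
\end{proof}

\subsection{Construction of the adapted part}

The identity $L(v)K(u)=\EE(v)$ says precisely that
\begin{equation}\label{exact}
\Delta_Nv=\Delta_N\big[v_N+D\Phi(w_N)\big(u+K(u)-w_N\big)\big]\qquad\text{for all }N.
\end{equation}
For $N/2<\ld_j\le N$, define $b_j$ and $\ell_j$ by
\[
b_j=\jb{v_N-D\Phi(w_N)w_N,e_j}_s,\qquad\jb{\ell_j,h}_s=\jb{D\Phi(w_N)h,e_j}_s .
\]
The last functional is continuous on $H^a$, so $\ell_j\in H^{2s-a}\subset H^{s+a}$. The formula for $v_N$ makes sense for every sequence $v\in\R^\N$, and we put $b_j=0$ and $\ell_j=0$ when $v_N\notin\WW$. Let
\[
N_1=\max(32,\ld_1),\qquad N_{m+1}=N_m^{4/3},\qquad n_m=\#\{j:\ld_j\le N_m\}.
\]
If $j\le n_{m+2}$, then $\sqrt N\le\sqrt2N_m^{8/9}\le N_m$. We have therefore defined an adapted affine map $A$, and \eqref{exact} is the identity \eqref{fac}.

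Fix $v\in\WW$ and write $L=L(v)$. Then $\ell_j=L^*e_j$, so $G(v)$ is the matrix of $LL^*$. This is an isomorphism by Lemma \ref{LEM:K}. As $L$ is invertible, $LL^*-\Id$ is Hilbert--Schmidt if and only if $L^*L-\Id$ is. By Lemma \ref{LEM:calc}\,(ii), this holds if and only if $u\in\GG_\Phi$.

It remains to check \eqref{reg}, for which the constants may depend on $v_*$. By \eqref{T1} and \eqref{app}, we have $\|v_N-D\Phi(w_N)w_N\|_{s+4a}\les N^{3a}$. Hence
\[
\sum_{N/2<\ld_j\le N}b_j^2\les N^{-2a}.
\]
Since $L$ is bounded on $H^{s-4a}$ and $H^{s+4a}$, the operator $LL^*$ is bounded on $H^{s+4a}$. Therefore,
\[
\|(\Id-P_{N_{m+1}})LL^*P_{N_m}\|_{H^s\to H^s}\les(N_m/N_{m+1})^{4a}=N_m^{-4a/3}.
\]
The $m$th term of the second series in \eqref{reg} is thus $O(n_m^2N_m^{-8a/3})=O(N_m^{-2a/3})$, which is summable. This completes the proof of Proposition \ref{PROP:fac}.

\section{Proof of Theorem \ref{THM:2}: Classification of the dispersion relations}\label{SEC:5}

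In this section, $a=d+1$ and $\GG_t=\GG_{\Phi_t}$. Reversing time changes the signs of $\omega$ and of the nonlinearity, but not $\Gamma$. We may thus assume that $t>0$.

\subsection{Paralinearization of the flow}

The linear flow is an isometry of each $H^r$, and
\[
\|fg\|_r\les\|f\|_r\|g\|_a+\|f\|_a\|g\|_r\qquad(r\geq a).
\]
Solutions starting in a small ball around a point of $U_t$ stay bounded in $H^a$ on $[0,t]$. We apply Gronwall's inequality to the equation and to its first two variations, first for $r=a$ and then for general $r$. This shows that $\Phi_t$ is tame of order $a$. The estimates are uniform for the flow between any two times in $[0,t]$.

Let $u$ be a solution with $u(0)=u_0\in H^\s$. The linearized equation is
\[
i\dt h=\omega(D)h+Bh,\qquad Bh=Vh+W\bar h,
\]
where $V=\pm(p+1)|u|^{2p}$ and $W=\pm p|u|^{2p-2}u^2$. We describe a real-linear operator $Z$ by the entries $Z^\pm(n,k)$ in
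\[
\ft{Zh}(n)=\sum_k\Big(Z^+(n,k)\ft h(n-k)+Z^-(n,k)\overline{\ft h(k-n)}\Big).
\]
Its Hilbert--Schmidt norm on $L^2$ is $\sqrt2$ times the $\ell^2$-norm of these entries. For $B$, the entries are $\ft V(k)$ and $\ft W(k)$. Set
\[
\varrho=\varrho(n,k)=\frac{\jb n}{\jb{n-k}},\qquad\chi=\chi(n,k)=\ind_{\{1/2\le\varrho\le2\}} .
\]
Note that $\chi=0$ implies $\jb n\les\jb k$. Let $\wt B$ be obtained by multiplying the entries of $B$ by $\chi$. It is bounded on every $H^r$. Hence the propagator $\wt T(t)$ of $i\dt h=(\omega(D)+\wt B)h$ is an isomorphism of every $H^r$, locally uniformly in $t$. We put
\[
R(t)=\Lambda^s\wt T(t)\Lambda^{-s},\qquad Z(t)=R(t)R(t)^*-\Id,
\]
where adjoints are now taken in $L^2$.

\begin{lemma}\label{LEM:para}
Let $u_0\in U_t\cap H^\s$. Then $u_0\in\GG_t$ if and only if $Z(t)$ is Hilbert--Schmidt on $L^2$.
\end{lemma}

\begin{proof}
Since $R(t)$ is invertible, it suffices to show that $T_{\Phi_t}(u_0)-\wt T(t)$ is Hilbert--Schmidt on $H^s$. Let $N$ be large, let $N/2<\ld_j\le N$, and set $h(t')=\wt T(t')\varphi_j$. Then $\|h\|_q\les N^q$ for $q\ge0$. Let $u_N$ be the solution with data $P_{\sqrt N}\,u_0$, and let $B_N$, $\wt B_N$ be the associated operators. On $[0,t]$, we have $\|u_N-u\|_a\les N^{-9a}$ and $\|u_N\|_{s+a}\les N^a$. Young's inequality gives
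\begin{align*}
\|(\wt B_N-\wt B)h\|_s&\les\|u_N-u\|_a\|h\|_{s+1}\les N^{s-8a},\\
\|(B_N-\wt B_N)h\|_s&\les\|u_N\|_{s+a}\|h\|_0\les N^a .
\end{align*}
In the second line, we used $\jb n\les\jb k$ on $\{\chi=0\}$. By \eqref{T1}, the linearized propagator along $u_N$ has norm $O(N^a)$ on $H^s$. Duhamel's formula then yields $\|(T_{\Phi_t}(u_0)-\wt T(t))e_j\|_s\les\ld_j^{-7a}$, which is square summable.
\end{proof}

\subsection{Evolution of the covariance}

Let $F=-i\Lambda^s\wt B\Lambda^{-s}$, so that $\dt R=(-i\omega(D)+F)R$. Entry by entry, we have
\begin{equation}\label{Zeq}
\dt Z=-i\Omega Z+FZ+ZF^*+S,\qquad Z(0)=0.
\end{equation}
Here, $\Omega$ multiplies the entries by
\[
\Omega^+=\omega(n)-\omega(n-k),\qquad\Omega^-=\omega(n)+\omega(k-n),
\]
and $S=F+F^*$ has the entries
\[
S^+=-i\chi\,(\varrho^s-\varrho^{-s})\ft V(k),\qquad S^-=-i\chi\,(\varrho^s+\varrho^{-s})\ft W(k).
\]
Let $\s'=\s-\alpha$. By the equation, $V$, $W$, $\dt V$, and $\dt W$ are locally bounded in $H^{\s'}$. Their Fourier coefficients are thus $O(\jb k^{-\s'})$.

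Given $N\ge1$, $k_0\in\Z^d$, and $0\le\beta\le\s-d$, we introduce the weights
\[
\theta(n)=\min\Big(1,\frac N{\jb n}\Big)^d,\qquad\vartheta(k)=\min\Big(1,\frac{\jb{k_0}}{\jb k}\Big)^\beta,
\]
and the norm
\[
\|Z\|_*^2=\sum_{\pm,n,k}\theta(n)^2\vartheta(k)^2|Z^\pm(n,k)|^2 .
\]
It is finite for every bounded operator, since $\theta\in\ell^2$. For $\tau>0$, set $\mm_\tau(\Omega)=\min(\tau,|\Omega|^{-1})$ and
\begin{align*}
\gamma_\tau(k)^2&=\sum_n\theta(n)^2\chi\Big[(\varrho^s-\varrho^{-s})^2\mm_\tau(\Omega^+)^2+(\varrho^s+\varrho^{-s})^2\mm_\tau(\Omega^-)^2\Big],\\
\NN(\tau)^2&=\sum_k\vartheta(k)^2\jb k^{-2\s'}\gamma_\tau(k)^2 .
\end{align*}
On $\{\chi=1\}$, we have $|\varrho^s-\varrho^{-s}|\asymp\big||n|^2-|n-k|^2\big|/\jb n^2$. The terms of \eqref{Gamma} with $\chi=0$ add up to $O(\jb k^{d+4})$. Therefore,
\begin{equation}\label{comp}
\gamma_1(k)^2\les\Gamma(k)\les\sup_N\gamma_1(k)^2+\jb k^{d+4}.
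\end{equation}
Directly from the definition, we also have
\begin{equation}\label{mono}
\gamma_\tau(k)\le\max(1,\tau/\tau')\,\gamma_{\tau'}(k).
\end{equation}
Finally, let $\psi_t(\Omega)=\int_0^te^{-it'\Omega}dt'$, so that $|\psi_t|\le2\mm_\tau$ for $0\le t\le\tau$.

\begin{lemma}\label{LEM:Z}
Suppose that $u$ exists on $[0,t_1]$. For $0\le t\le\tau\le t_1$,
\[
\|Z(t)\|_*\les\NN(\tau),\qquad\|Z(t)-\psi_t(\Omega)S(0)\|_*\les\tau\NN(\tau).
\]
The constants are independent of $t$, $\tau$, $N$, and $k_0$.
\end{lemma}

\begin{proof}
Decompose $F$ according to the frequency $\ell$ of $V$ or $W$. Multiplying $Z$ on the left by one such piece, or on the right by its adjoint, moves the entries injectively, up to conjugation. An entry at $(n',k')$ is sent to a position $(n,k)$ with $\jb n\asymp\jb{n'}$ and $\big||k|-|k'|\big|\le|\ell|$, and it is multiplied by $O(|\ft V(\ell)|+|\ft W(\ell)|)$. In this situation, $\theta(n)\vartheta(k)\les\jb\ell^\beta\theta(n')\vartheta(k')$. Since $\beta\le\s-d$, we obtain
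\[
\|FZ+ZF^*\|_*\les\sum_\ell\jb\ell^\beta\big(|\ft V(\ell)|+|\ft W(\ell)|\big)\|Z\|_*\les\|Z\|_* .
\]
Duhamel's formula for \eqref{Zeq} and an integration by parts give
\[
Z(t)=\psi_tS(0)+\int_0^t\psi_{t-t'}\,\dt S(t')\,dt'+\int_0^te^{-i(t-t')\Omega}(FZ+ZF^*)(t')\,dt'.
\]
As $\|\mm_\tau S\|_*+\|\mm_\tau\dt S\|_*\les\NN(\tau)$, the first bound follows from Gronwall's inequality. Substituting it back gives the second.
\end{proof}

\subsection{Quasi-invariance}

Take $\beta=0$ and $\tau=t$. Under the assumption of Theorem \ref{THM:2}\,(i), \eqref{comp} and \eqref{mono} give
\[
\NN(t)^2\les_t\sum_k\jb k^{-2(s-a-\alpha)+2(s-s_*)}<\infty,
\]
uniformly in $N$. Letting $N\to\infty$ in Lemma \ref{LEM:Z}, we see that $Z(t)$ is Hilbert--Schmidt. Hence $\GG_t=U_t\cap H^\s$ and $\Phi_t(\GG_t)=U_{-t}\cap H^\s$. Part (i) now follows from Theorem \ref{THM:1}.

\subsection{Singularity}

Let $q=2p(d+1)$. We denote by $\mathcal P$ the set of $u_0\in H^\s$ whose potentials $V$ and $W$ at time $0$ satisfy
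\[
\inf_k\jb k^{s+q}\min\big(|\ft V(k)|,|\ft W(k)|\big)>0 .
\]

\begin{lemma}\label{LEM:P}
We have $\mu(\mathcal P)=1$.
\end{lemma}

\begin{proof}
Up to sign, $\ft V(k)$ and $\ft W(k)$ are polynomials of degree $2p$ in the complex Gaussian coefficients of $u_0$ and their conjugates, with non-negative coefficients. Any two monomials have a non-negative inner product in $L^2(\mu)$. Keeping one monomial in which one frequency is $k$ and the others are $0$, we find that both $L^2(\mu)$-norms are $\gtrsim\jb k^{-s}$.

The Carbery--Wright inequality \cite{CW} states that a real Gaussian polynomial $X\neq0$ of degree at most $2p$ satisfies
\[
\operatorname{Prob}\big(|X|\le\delta\|X\|_{L^2}\big)\le C_p\,\delta^{1/(2p)}.
\]
Apply it to the real or the imaginary part, with $\delta=\jb k^{-q}$. The resulting bounds are summable in $k$, and each coefficient is almost surely non-zero. The Borel--Cantelli lemma concludes the proof.
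\end{proof}

The difficulty with a general $\omega$ is that no fixed frequency $k$ need dominate the Hilbert--Schmidt norm. We therefore choose the frequency and the time scale together.

\begin{lemma}\label{LEM:dens}
Let $u_0\in\mathcal P$. Suppose that there is $M<\infty$ such that, for all small $\tau>0$, the set $E_\tau=\{t\in[0,\tau]:\|Z(t)\|_{\HS}\le M\}$ has measure at least $\tau/2$. Then $\sup_k\jb k^{-2(s+s_*)}\Gamma(k)<\infty$.
\end{lemma}

\begin{proof}
We have $|\psi_t(\Omega)|=2|\sin(t\Omega/2)|/|\Omega|$. Hence there is an absolute constant $c>0$ such that, for each $\Omega$, the bound $|\psi_t(\Omega)|\ge c\,\mm_\tau(\Omega)$ holds outside a subset of $[0,\tau]$ of measure at most $\tau/4$. By Lemma \ref{LEM:Z},
\[
\|\mm_\tau S(0)\|_*^2\les\frac1\tau\int_{E_\tau}\|\psi_tS(0)\|_*^2\,dt\les M^2+\tau^2\NN(\tau)^2 .
\]
Keep only the entries with $k=k_0$ on the left. Since $u_0\in\mathcal P$, we obtain
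\begin{equation}\label{low}
\jb{k_0}^{-s-q}\gamma_\tau(k_0)\les M+\tau\NN(\tau),
\end{equation}
uniformly in $N$, $k_0$, and small $\tau$.

Set
\[
b=s+q-\s'+d=q+a+\alpha+d,\qquad\beta=2b,\qquad\tau(k)=\tau_0\jb k^{-b},
\]
where $\tau_0>0$ is small. The condition $\beta\le\s-d$ holds because $s\ge s_*$. For fixed $N$, the function $\gamma_1$ is bounded. We can therefore choose $k_0$ to maximize $\jb k^{-s-q}\gamma_{\tau(k)}(k)$. Call the maximum $X$, and take $\tau=\tau(k_0)$.

Write $x=\jb k/\jb{k_0}$. By \eqref{mono} and the choice of $k_0$,
\[
\gamma_\tau(k)\le\max(1,x)^b\,\gamma_{\tau(k)}(k)\le\max(1,x)^b\jb k^{s+q}X.
\]
Since $s+q-\s'=b-d\geq0$, it follows that
\[
\vartheta(k)\jb k^{-\s'}\gamma_\tau(k)\le\max(1,x)^{-b}\jb k^{b-d}X\le\min(1,x^{-d})\jb{k_0}^{b-d}X .
\]
Squaring and summing over $k$, we get $\NN(\tau)\les\jb{k_0}^{b-d/2}X$, and so $\tau\NN(\tau)\les\tau_0X$. Thus \eqref{low} becomes $X\les M+\tau_0X$. Fixing $\tau_0$ small, independently of $N$, we conclude that $X\les M$. By \eqref{mono} again,
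\[
\gamma_1(k)\le\tau(k)^{-1}\gamma_{\tau(k)}(k)\les\tau_0^{-1}M\jb k^{s+q+b}
\]
for all $k$ and $N$. Since $q+b\le s_*$, the lemma follows from \eqref{comp}.
\end{proof}

We now prove Theorem \ref{THM:2}\,(ii). We restart the flow at a density point of the set of times at which the criterion holds. A similar use of density points appears in \cite{NT}.

Fix $u_0\in H^\s$. By Lemma \ref{LEM:para}, almost every $t_0>0$ with $u_0\in\GG_{t_0}$ is a density point of the set $\{t:\|Z(t)\|_{\HS}\le M\}$ for some $M$. For the solution with data $\Phi_{t_0}(u_0)$, the operator $R$ at time $t-t_0$ is $R(t)R(t_0)^{-1}$. The corresponding operator $Z$ equals
\[
Z(t)+R(t)\big[(R(t_0)^*R(t_0))^{-1}-\Id\big]R(t)^* .
\]
The bracket is a fixed Hilbert--Schmidt operator, and $R(t)$ is locally bounded. Thus the hypothesis on $Z$ in Lemma \ref{LEM:dens} holds for the data $\Phi_{t_0}(u_0)$. By our assumption on $\Gamma$, the conclusion of that lemma is false. Therefore, $\Phi_{t_0}(u_0)\notin\mathcal P$.

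The sets involved are jointly Borel in $(t_0,u_0)$. By Fubini's theorem, for almost every $t_0$, the measure $(\Phi_{t_0})_*(\ind_{\GG_{t_0}}\mu)$ is carried by the complement of $\mathcal P$. On the other hand, this measure is absolutely continuous by Theorem \ref{THM:1}. Lemma \ref{LEM:P} then forces $\mu(\GG_{t_0})=0$, and the singular part of Theorem \ref{THM:1} gives (ii).

The last assertions of Theorem \ref{THM:2} follow from (i) and (ii). Here we use that $U_t$ is a neighborhood of $0$, so that $\mu(U_t)>0$.

\subsection{Proof of Corollary \ref{COR}}

Write $\Gamma=\Gamma^-+\Gamma^+$ for the two sums in \eqref{Gamma}, in that order. The summand in $\Gamma^+$ is always $O(\jb k^4\jb n^{-2})$.

(i) Since $d=1$, we have $\Gamma^+(k)\les\jb k^4$. If $n\mapsto\omega(n)+\omega(k-n)$ is constant for some $k$, then $\Gamma^-(k)=\infty$. Otherwise, these are non-constant polynomials in $n$ of bounded degree. Their coefficients are polynomials in $k$, so their leading coefficients are bounded away from zero, uniformly in $k\in\Z$. Factoring them over $\C$ shows that $\Gamma^-$ is bounded.

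(ii) Suppose that $Q$ is not definite. We claim that $\omega$ is bounded on an infinite subset of $\Z^d$, so that $\Gamma^-(0)=\infty$. If $Q$ has a kernel, take the lattice points near a line in the kernel. If $Q$ is indefinite, restrict it to a rational plane on which it is indefinite. There, $\omega$ is a product of two real linear forms, and the claim follows from Dirichlet's approximation theorem.

Now let $Q$ be definite. Then $\Gamma^-(k)\les\sum_n\jb n^{-4}\asymp\Gamma^-(0)$, which is finite exactly when $d\le3$. If $Q$ is scalar, then also $\Gamma^+(k)\les\sum_n\jb n^{-4}$. In general,
\[
\omega(n)-\omega(n-k)=2n\cdot Qk-k\cdot Qk .
\]
If $d=2$ and $k\neq0$, one coordinate of $Qk$ is bounded away from zero. Summing first in that coordinate of $n$ gives $\Gamma^+(k)\les\jb k^4$. If $d=3$ and $Q$ is not scalar, choose $k\in\Z^3$ which is not an eigenvector of $Q$. For large $N$, there are $\gtrsim N^2$ lattice points with $|n|\asymp|n\cdot k|\asymp N$ within a bounded distance of the plane $(Qk)^\perp$. Each of them contributes $\gtrsim N^{-2}$, so $\Gamma^+(k)=\infty$.

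(iii) We have $\Gamma^-(k)\les\sum_n\jb n^{-2\alpha}\asymp\Gamma^-(0)$. For $|n|\ge2\jb k$,
\[
\big||n|^\alpha-|n-k|^\alpha\big|\asymp|n|^{\alpha-2}\big||n|^2-|n-k|^2\big| .
\]
Hence $\Gamma^+(k)\les\sum_n\jb n^{-2\alpha}+\jb k^{d+4}$, and the claim follows.

\section{Proof of Theorem \ref{THM:3}: Quasi-invariance under the KP-II equation}\label{SEC:6}

Here, $d=2$, $a=5$, and $\omega(n)=n_2^2/n_1-n_1^3$ for $n_1\ne0$. We complexify $H^0$ when working with Fourier coefficients.

\subsection{Paralinearization of the flow}

The dispersion is skew-adjoint and commutes with $\Lambda$. By the Kato--Ponce commutator estimate \cite{KP}, a solution of $\dt f+i\omega(D)f+\partial_x(uf)=g$ satisfies
\[
\frac d{dt}\|f\|_r\les\|u\|_3\|f\|_r+\|u\|_{r+1}\|f\|_3+\|g\|_r\qquad(r\ge3).
\]
Likewise, $\frac d{dt}\|u\|_r\les\|u\|_3\|u\|_r$. The first variation $h$ of the flow solves the linear equation above with $g=0$, and the second variation solves it with $g=-\partial_x(hh')$. For $r=3$ and $r=4$, the coefficients in the estimate are controlled by $\|u\|_5$. Using these two cases first and then general $r$, we obtain \eqref{T0}--\eqref{T2}. The same estimates for difference quotients give the $C^2$-regularity. Together with \cite{Bo}, this shows that $\Phi_t:H^5\to H^5$ is tame of order $5$.

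The linearized equation is $i\dt h=(\omega(D)+B)h$, where $B$ has the entries $n_1\ft u(k)$. Define $\varrho$, $\chi$, $\wt B$, $\wt T$, and $R$ as in Section \ref{SEC:5}. The skew-adjoint part of $\Lambda^r\wt B\Lambda^{-r}$ has entries $O(\jb k|\ft u(k)|)$, so it is bounded on $L^2$. By energy estimates, $\wt T(t)$ is again an isomorphism of every $H^r$. The estimates in the proof of Lemma \ref{LEM:para} allow for one derivative in $B$, so that lemma applies without change. In view of Theorem \ref{THM:1}, it suffices to show that $R(t)^*R(t)-\Id$ is Hilbert--Schmidt for every $u_0\in H^\s$.

\subsection{A normal form reduction for the linearized equation}

Let $J=\Lambda^s\wt B\Lambda^{-s}$, and write $m=n-k$. For $n_1m_1k_1\ne0$, the phase function is
\[
\phi(n,k)=\omega(n)-\omega(m)-\omega(k)=-3n_1m_1k_1-\frac{(n_1k_2-n_2k_1)^2}{n_1m_1k_1}.
\]
Define
\[
y(n,k)=\chi\,\frac{n_1\varrho^s-m_1\varrho^{-s}}{\phi(n,k)},
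\]
with $y=0$ when $n_1m_1k_1=0$. Let $Y[f]$ be the complex-linear operator with entries $y(n,k)\ft f(k)$, and let $Y=Y[u(t)]$. Then
\[
\dt Y+i[\omega(D),Y]=Y[-u\partial_xu]+i(J-J^*).
\]
Since $\dt R=-i(\omega(D)+J)R$, we obtain, on smooth functions,
\begin{equation}\label{NF}
\frac d{dt}\,R^*(\Id+Y)R=R^*\big(Y[-u\partial_xu]+i(J^*Y-YJ)\big)R .
\end{equation}
As $R$ is locally bounded, Theorem \ref{THM:3} follows by integrating \eqref{NF} and using the next lemma.

\begin{lemma}
We have $\|Y[f]\|_{\HS}\les\|f\|_3$ and $\|J^*Y-YJ\|_{\HS}\les\|u\|_8^2$.
\end{lemma}

\begin{proof}
Let $\rho(n)=n_1^2+n_2^2/n_1^2$. Summing first in $n_2$, we have
\begin{equation}\label{rho}
\sum_{n_1\ne0}\sum_{n_2}\rho(n)^{-2}\les\sum_{n_1\ne0}n_1^{-2}<\infty.
\end{equation}
The two terms of $\phi$ have the same sign. Moreover, $|n_1|\le2|m_1k_1|$ and $|m_1|\le2|n_1k_1|$. It follows that
\[
n_1^2\les|\phi|,\qquad(n_1k_2-n_2k_1)^2\le2n_1^2k_1^2|\phi|,
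\]
and hence $\rho(n)\les\jb k^2|\phi|$. The numerator of $y$ is $O(\jb k)$ on $\{\chi=1\}$. Therefore,
\begin{equation}\label{ybd}
|y(n,k)|\les\jb k^3\rho(n)^{-1}.
\end{equation}
Together with \eqref{rho}, this proves the first estimate.

For the second, put $\kappa=\jb k+\jb\ell$. The entries of $J$ and of $J^*$ at $(n,\ell)$ both have the form $(n_1+O(\jb\ell))\ft u(\ell)$. This includes the entries that vanish because of $\chi$ or because $n_1=\ell_1$. The entry of $J^*Y-YJ$ at $(n,k')$ is therefore the sum over $k+\ell=k'$ of $\ft u(k)\ft u(\ell)$ times
\begin{equation}\label{symb}
n_1\big(y(n-\ell,k)-y(n,k)\big)+O(\kappa)\big(|y(n-\ell,k)|+|y(n,k)|\big).
\end{equation}
We claim that \eqref{symb} is $O(\kappa^6/\rho(n))$. When $n_1\ne\ell_1$, we have $\rho(n)\les\kappa^2\rho(n-\ell)$. Thus \eqref{ybd} controls the second term, and also the first one if $|n_1|\le10\kappa$.

Suppose that $|n_1|>10\kappa$. Along the segment from $n$ to $n-\ell$, we have $\chi=1$ and $\rho\asymp\rho(n)$, and the lower bounds on $\phi$ remain valid. On this segment, the $n$-gradient of the numerator of $y$ is $O(\kappa/|n_1|)$. Since $|n_1k_2-n_2k_1|\le|\phi|$, we also have $|\nabla_n\phi|\les\kappa|\phi|/|n_1|$. Hence
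\[
|\nabla_ny|\les\frac{\kappa^4}{|n_1|\,\rho(n)},
\]
and the claim follows from the mean value theorem. By Minkowski's inequality and \eqref{rho},
\[
\|J^*Y-YJ\|_{\HS}\les\Big(\sum_k\jb k^6|\ft u(k)|\Big)^2\les\|u\|_8^2 .\qedhere
\]
\end{proof}

\end{document}
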